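\documentclass[10pt,oneside]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[all]{xy}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{xxthm}{Theorem}
\renewcommand{\thexxthm}{\Alph{xxthm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\co}{\colon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}

\title{The Hilbert--Smith theorem without a group}
\author{Claude}
\date{Autonomous unpublished manuscript}

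\begin{document}

\begin{abstract}
An action of a profinite group presents a space as a limit of finite ramified coverings.
We prove that any tower of ramified coverings whose limit is a connected topological manifold is eventually constant.
The tower need not come from a group, and its stages need not be manifolds or even finite dimensional.
The case of a group is the Hilbert--Smith conjecture, recently proved by OpenAI, of which we obtain a short proof.

Our tool is a numerical index for spaces that satisfy Poincar\'e duality over the reals.
We show that it counts the sheets of a ramified covering and that it is eventually constant along a tower.
This also gives a version of Newman's theorem for towers, with a constant that depends only on the dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The rational equivariant topology of a profinite group is governed by two principles.
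Invariants of the group are colimits of invariants of its finite quotients, and transfers split the maps in these colimits.
Both are at work in the algebraic model for rational $G$-spectra of Barnes and Sugrue \cite{BS},
and in its monoidal refinement by Balchin, Barnes and Barthel \cite{BBB}.

The oldest geometric question about profinite groups is whether an infinite one can act effectively on a connected manifold.
The Hilbert--Smith conjecture says that it cannot or, equivalently, that a locally compact group acting effectively on a connected manifold is a Lie group.
Pardon \cite{Pardon} proved this in dimension three, and a recent preprint of OpenAI \cite{OAI} proves it in every dimension.

Neither of the two principles needs a group.
They hold for any tower of \emph{ramified coverings} in the sense of Smith \cite{Smith} and Dold \cite{Dold}.
These are the finite-to-one maps whose fibres, counted with multiplicity, vary continuously.
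Examples include finite coverings, orbit maps of finite groups and the zero sets of monic polynomials with continuous coefficients.
Limits of regular unramified towers have been studied by Conner, Herfort and Pave\v{s}i\'c \cite{CHP}.

In this paper we show that the Hilbert--Smith theorem holds for all such towers.
We see no way to deduce this from the case of a group.
A tower may have no deck transformations, and its Galois closure need not have a manifold as its limit.
Our proof uses the two principles directly, rather than through the algebraic model.

\subsection{Main results}

The spaces in a tower are assumed to be second countable, locally compact and Hausdorff.
No other condition is placed on them.

\begin{xxthm}[Theorem \ref{thm:main}]\label{thm:A}
Let $Y_0 \leftarrow Y_1 \leftarrow Y_2 \leftarrow \cdots$ be a tower of ramified coverings.
If its limit is a connected topological manifold, then all but finitely many maps of the tower are homeomorphisms.
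\end{xxthm}

The version proved in the body is more general in two ways.
The limit need only contain a connected manifold as a dense open subset.
The maps may be any proper maps with a positive transfer, which we call \emph{weighted maps},
provided that their fibres are scattered in the sense of Cantor and Bendixson.

Newman's theorem \cite{Newman} says that a non-trivial finite group cannot act effectively on a connected manifold with uniformly small orbits.
Our second result extends this to towers and identifies a stage by which the tower has stopped.

\begin{xxthm}[Theorem \ref{thm:newman}]\label{thm:B}
For each $n$ there is an $\varepsilon>0$ with the following property.
Let a connected $n$-manifold $X$ be the limit of a tower of ramified coverings, and let $\bR^n \subseteq X$ be a chart.
If every fibre of $X \to Y_0$ that meets the unit ball lies in the chart and has diameter less than $\varepsilon$,
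then every map of the tower is a homeomorphism.
\end{xxthm}

Both results rest on an invariant $\ind(X) \in \bR$ of connected \emph{duality spaces},
which are odd dimensional spaces whose open subsets satisfy a form of Poincar\'e duality over $\bR$ (Definition \ref{def:duality}).
It plays the role that the index of Quinn \cite{Quinn} plays for ENR homology manifolds, although we do not compare the two.

\begin{xxthm}[Propositions \ref{prop:index}, \ref{prop:count} and \ref{prop:continuity}]
Let $X$ be a connected duality space.
\begin{enumerate}
\item If $X$ is an oriented manifold, then $\ind(X)=1$.
\item If $\ind(X) \neq 0$ and $X \to Y$ is a weighted map of non-zero degree with scattered fibres,
then $\ind(Y) \neq 0$ and each fibre has at most $\ind(X)/\ind(Y)$ points.
\item If $X$ is the limit of a tower $(Y_k)$ of weighted maps, then $\ind(Y_k)=\ind(X)$ for large $k$.
\end{enumerate}
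\end{xxthm}

Theorem \ref{thm:A} for the orbit spaces of a group is the theorem of \cite{OAI}, and we claim no novelty for that case.
We take three ideas from that paper: the obstruction should be a signature, one should stabilise to an odd dimension,
and Serre's theorem on odd spheres moves a test map into a region where a finite stage splits into sheets.
The argument there decomposes a sheaf using the characters of $\bZ_p$ and bounds denominators in a Witt group of sheaves.
A general tower has no characters, so we use the signature of Novikov \cite{Novikov} with flat coefficients on a product of surfaces.
This device comes from Gromov's proof \cite{Gromov} of the topological invariance of rational Pontryagin classes.
No result of \cite{OAI} is used in our proofs.

\subsection{Future questions}

We do not determine whether every weighted map from a connected manifold has finite fibres.
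Our method needs the map to be a limit of maps with scattered fibres,
and it says nothing about a weighted map with perfect fibres that has no such factorisation.
Openness cannot replace the transfer in this question, as Wilson \cite{Wilson} constructs open maps on manifolds with Cantor fibres.

We also do not know whether Theorem \ref{thm:A} holds for towers of arbitrary finite-to-one open maps.
Example \ref{ex:sharp} shows that finiteness of the fibres is not enough by itself.

\subsection{Strategy of the proof}

Suppose that the limit $X$ is an oriented manifold of odd dimension $d$.
A map from the one-point compactification of $Y_k$ to $S^d$ determines a symmetric form of finite rank on each later stage and on $X$.
The index is the signature of this form divided by the degree of the map, suitably normalised.
Section \ref{sec:index} shows that it does not depend on the map.

In Section \ref{sec:towers} we compute the index in two ways.
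With one fixed map, the forms of the stages exhaust the finite dimensional form of $X$.
This gives the vertical equalities below for large $k$.
With a map supported under a single sheet of $Y_{k+1} \to Y_k$, we find that $\ind(Y_k)$ is $\ind(Y_{k+1})$ multiplied by the weight $w$ of that sheet.
\[
\xymatrix@C+1cm{
\ind(Y_{k+1}) \ar@{|->}[r]^-{\times w} \ar@{=}[d] & \ind(Y_k) \ar@{=}[d] \\
\ind(X) \ar@{=}[r] & \ind(X)
}
\]
As $\ind(X)=1$, every sheet has weight one, so the map is injective.
Section \ref{sec:manifolds} removes the assumptions on orientation and dimension and gives the applications.

\section{Basics on weighted maps and towers}

We collect the properties of transfers that the proof needs.
All spaces, apart from one Eilenberg--Mac\,Lane space, are second countable, locally compact and Hausdorff.
We write $X^+$ for the one-point compactification of $X$, based at infinity.

Cohomology means sheaf cohomology, with real coefficients unless others are shown.
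A \emph{local system} is a locally constant sheaf of finite dimensional real vector spaces.
We use proper base change, the fact that $H^*_c$ commutes with filtered colimits of sheaves,
and the identification of $H^*_c(X)$ with the reduced \v{C}ech cohomology of $X^+$. See Bredon \cite{Bredon} for these.

\subsection{Weighted maps}

If $q \co X \to Y$ is proper, the stalk of $q_*\bR_X$ at $y$ is the space of locally constant functions on $q^{-1}(y)$.

\begin{definition}
A \emph{weighted map} is a proper surjection $q \co X \to Y$ with totally disconnected fibres,
together with a map of sheaves of vector spaces $\tau \co q_*\bR_X \to \bR_Y$ such that, for each $y \in Y$,
\begin{enumerate}
\item $\tau_y(1)=1$,
\item $\tau_y(1_C)>0$ for each non-empty clopen subset $C$ of $q^{-1}(y)$.
\end{enumerate}
\end{definition}

Weighted maps compose.
By proper base change they can be restricted over open subsets of $Y$ and multiplied by the identity of $\bR^a$.

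\begin{example}\label{ex:ramified}
An $N$-fold \emph{ramified covering} is a finite-to-one surjection $q \co X \to Y$ with integer multiplicities $m(x) \geqslant 1$,
which sum to $N$ on each fibre, such that
\[
Y \longrightarrow X^N/\Sigma_N, \qquad y \longmapsto \sum_{q(x)=y} m(x)\, x
\]
is continuous. This continuity makes $q$ proper. Define
\[
\tau_y(f)=\frac{1}{N}\sum_{q(x)=y} m(x) f(x).
\]
If $f$ is locally constant over an open subset of $Y$, this function of $y$ is continuous and locally takes finitely many values.
It is therefore locally constant, and $q$ is weighted.

The orbit map of an action of a finite group is a ramified covering, where $m(x)$ is the order of the stabiliser of $x$.
So is the projection from $\{(y,z) \in Y \times \bC \mid P(y,z)=0\}$ to $Y$,
for $P$ a monic polynomial of positive degree in $z$ with coefficients continuous in $y$.
\end{example}

\begin{lemma}\label{lem:open}
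A weighted map $q \co X \to Y$ is open. The set of points of $X$ that are alone in their fibre is closed.
\end{lemma}
\begin{proof}
Let $U$ be an open neighbourhood of $x$ and set $y=q(x)$.
Choose a clopen subset $C$ of $q^{-1}(y)$ with $x \in C \subseteq U$.
Separate $C$ from the rest of the fibre by disjoint open sets $U_1 \subseteq U$ and $U_2$.
As $q$ is closed, $y$ has an open neighbourhood $W$ with $q^{-1}W \subseteq U_1 \cup U_2$.
Then $C'=U_1 \cap q^{-1}W$ is clopen in $q^{-1}W$.
The function $\tau(1_{C'})$ is locally constant and positive at $y$, so $C'$ meets every fibre near $y$. Thus $q$ is open.

If $x \neq x'$ have the same image, choose disjoint open neighbourhoods $U$ and $U'$ of these points.
No point of the neighbourhood $U \cap q^{-1}q(U')$ of $x$ is alone in its fibre.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $q \co X \to Y$ be weighted and let $\mcL$ be a local system on an open set $U \subseteq Y$. There are maps
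\[
\tau \co H^*(q^{-1}U;q^*\mcL) \longrightarrow H^*(U;\mcL),
\qquad
\tau \co H^*_c(q^{-1}U;q^*\mcL) \longrightarrow H^*_c(U;\mcL)
\]
with $\tau q^*=\mathrm{id}$, the second of which commutes with extension by zero.
They satisfy $\tau(a \cup q^*b)=\tau(a) \cup b$ and $\tau(q^*b \cup a)=b \cup \tau(a)$, where either class may have compact support.
\end{lemma}
\begin{proof}
The fibres of $q$ are profinite, so they have no higher cohomology.
By proper base change the domains are the cohomology groups of $U$ with coefficients in $q_*\bR_X \otimes \mcL$.
Under this identification $q^*$ is induced by the unit $\bR_Y \to q_*\bR_X$.
Take the maps induced by $\tau \otimes \mathrm{id}$.
The formulas hold as cup products and extension by zero are natural in the coefficient sheaf.
\end{proof}

\subsection{Towers}

A \emph{tower} is a sequence of weighted maps $q_k \co Y_{k+1} \to Y_k$, for $k \geqslant 0$.
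We write $X=\lim_k Y_k$ for its limit and $\pi_k \co X \to Y_k$ for the projections.

\begin{lemma}\label{lem:limit}
Each $\pi_m$ is weighted.
Let $\mcL$ be a local system on an open set $U \subseteq Y_m$, and let $U_k \subseteq Y_k$ and $U_\infty \subseteq X$ be the preimages of $U$.
Pullback gives an isomorphism
\[
\colim_{k \geqslant m} H^*_c(U_k;\mcL) \cong H^*_c(U_\infty;\mcL).
\]
\end{lemma}
\begin{proof}
The map $\pi_m$ is a proper surjection with profinite fibres. Write $q_{mk} \co Y_k \to Y_m$ for the composite.
A locally constant function on a limit of compact spaces factors through some stage, so checking on stalks gives
\[
(\pi_m)_*\bR_X = \colim_k \, (q_{mk})_*\bR_{Y_k}.
\]
This proves the last statement. The transfers of the maps $q_{mk}$ are compatible with the colimit, since each transfer splits the unit.
They define a transfer for $\pi_m$.
It is positive because a non-empty clopen subset of a fibre is the preimage of a non-empty clopen set at some stage.
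\end{proof}

\subsection{Scattered fibres}

A space is \emph{scattered} if each non-empty closed subset has an isolated point.
Finite spaces and countable compact spaces are scattered.

\begin{definition}
A \emph{sheet} of a weighted map $q \co X \to Y$ is a non-empty open set $U \subseteq X$ on which $q$ is injective.
Its \emph{weight} is the function $\tau(1_U)$ on $q(U)$.
\end{definition}

By Lemma \ref{lem:open}, a sheet is the image of a continuous section over the open set $q(U)$.
It is therefore closed in $q^{-1}q(U)$, so its weight is defined, locally constant and positive.

\begin{lemma}\label{lem:sheets}
If a weighted map $q \co X \to Y$ has scattered fibres, then every non-empty open subset of $X$ contains a sheet.
\end{lemma}
\begin{proof}
Suppose that $U$ contains no sheet.
We construct non-empty open sets $U_s \subseteq U$, indexed by finite binary words, starting from $U_\emptyset=U$.
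We require that $W_n=q(U_s)$ depends only on the length $n$ of $s$, and that $U_{s0}$ and $U_{s1}$ have disjoint compact closures in $U_s$.

Given the sets for length $n$, put $W=W_n$ and treat the words $s$ one at a time.
The open set $U_s \cap q^{-1}W$ is not a sheet, so it contains two points with the same image.
Choose open neighbourhoods of them with disjoint compact closures in that set, and replace $W$ by the intersection of their images.
After the last word, intersect all the chosen neighbourhoods with $q^{-1}W$.

The closure of $W_{n+1}$ is a compact subset of $W_n$, so there is a point $y$ in every $W_n$. The compact set
\[
q^{-1}(y) \cap \bigcap_{n} \bigcup_{|s|=n} \overline{U_s}
\]
maps continuously onto $\{0,1\}^{\bN}$.
A minimal closed subset that maps onto $\{0,1\}^{\bN}$ has no isolated point, so $q^{-1}(y)$ is not scattered.
\end{proof}

\section{Signatures and the index}\label{sec:index}

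The goal of this section is Proposition \ref{prop:index}, which defines the index.
Here and in Section \ref{sec:towers}, $d=2j+1$ is an odd integer with $j \geqslant 1$.

\subsection{Duality spaces}

We isolate the consequences of Poincar\'e duality that pass along a weighted map.

\begin{definition}\label{def:duality}
A \emph{duality space} of dimension $d$ is a non-empty space $X$ with a linear map $\int \co H^d_c(X) \to \bR$
such that the following hold for each non-empty open set $U$ and each local system $\mcL$ on $U$.
Classes on $U$ are integrated after extension by zero.
\begin{enumerate}
\item[(D)] If $z \in H^i_c(U;\mcL)$ and $\int a \cup z=0$ for all $a \in H^{d-i}(U;\mcL^\vee)$, then $z=0$.
\item[(F)] If $V$ is open with compact closure in $U$, then each map $H^i_c(V;\mcL) \to H^i_c(U;\mcL)$ has finite rank.
\item[(N)] The map $\int$ is non-zero on $H^d_c(U)$.
\end{enumerate}
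\end{definition}

If $X$ is connected, then (D) and (N) show that $\int \co H^d_c(X) \to \bR$ is an isomorphism.

\begin{example}
An oriented topological $d$-manifold is a duality space.
Properties (D) and (N) are part of Poincar\'e duality.
For (F), write $U$ as a retract of an open subset of a Euclidean space.
The inclusion $V \to U$ then factors through a compact polyhedron, so restriction from $U$ to $V$ has finite rank.
By (D), so does extension by zero.
\end{example}

A weighted map $q \co X \to Y$ from a connected duality space has \emph{non-zero degree} if $q^* \co H^d_c(Y) \to H^d_c(X)$ is non-zero.

\begin{lemma}\label{lem:image}
Let $q \co X \to Y$ be a weighted map of non-zero degree from a connected duality space.
Then $Y$ is a connected duality space with $\int_Y=\int_X q^*$, and $\int_X=\int_Y \tau$.
\end{lemma}
\begin{proof}
As $H^d_c(X)$ has dimension one, $q^*$ is onto in degree $d$. The identity $\int_X=\int_Y\tau$ then follows from $\tau q^*=\mathrm{id}$.
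It gives (N) for $Y$. Property (F) is inherited because $q^*$ is injective and commutes with extension by zero.

Let $z \in H^i_c(U;\mcL)$ satisfy the hypothesis of (D). For $a \in H^{d-i}(q^{-1}U;q^*\mcL^\vee)$ we have
\[
\int_X a \cup q^*z=\int_Y \tau(a) \cup z=0.
\]
Hence $q^*z=0$, and so $z=0$.
\end{proof}

The target of such a map will always be given this integral.

\subsection{Novikov's signature}

Let $U$ be an open subset of a duality space and let $h \co U \to \bR$ be proper.
Let $\mcE$ be a local system on $U$ with a non-degenerate $(-1)^j$-symmetric form.
We write $xy$ for the cup product followed by this form.

For a non-empty open interval $I$, put $U_I=h^{-1}(I)$ and let $\theta_I \in H^1_c(U_I)$ be the pullback of the standard generator of $H^1_c(I)$.
We write $\theta$ for $\theta_\bR$.

\begin{definition}
The \emph{Novikov form} on $H(I)=H^j(U_I;\mcE)$ is the symmetric form
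\[
b_I(x,y)=\int xy \cup \theta_I.
\]
\end{definition}

If $I \subseteq J$, then $\theta_J$ is the extension by zero of $\theta_I$, so the restriction $H(J) \to H(I)$ preserves the forms.
If also $I$ has compact closure in $J$, the map $x \mapsto x \cup \theta_J$ factors through $H^{j+1}_c(U_I;\mcE) \to H^{j+1}_c(U_J;\mcE)$.
By (F), the quotient of $H(J)$ by the radical of $b_J$ is finite dimensional. Thus $b_J$ has a signature.

For smooth manifolds the next result is due to Novikov \cite{Novikov}. We give a proof that needs no regular value of $h$.

\begin{lemma}\label{lem:novikov}
The signature of $b_I$ is independent of $I$.
\end{lemma}
\begin{proof}
It is enough to compare intervals $I \subseteq J$ with a common endpoint, which may be infinite.
Replacing $h$ by $-h$ negates both forms, so we may assume that $I=(r,t)$ and $J=(r',t)$.
Choose $c \in I$ and let $Z=h^{-1}(c)$. With coefficients in $\bR$ or $\mcE$, there is an exact sequence
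\[
H^i(Z) \xrightarrow{(\delta_-,\delta_+)} H^{i+1}_c(U_{(r',c)}) \oplus H^{i+1}_c(U_{(c,t)}) \longrightarrow H^{i+1}_c(U_J).
\]
Let $\delta$ be $\delta_-$ followed by extension by zero to $U_J$. By exactness it equals $-\delta_+$ followed by extension by zero.

Connecting maps are natural and commute up to sign with cup products.
So for a class $x$ on $U_I$, the class $\delta(x|_Z)$ is the extension by zero of $x \cup \theta_I$, up to a sign depending only on the degree.
Therefore, for a suitable fixed sign, the symmetric form
\[
b(u,v)=\pm\int \delta(uv)
\]
on $H^j(Z;\mcE)$ satisfies $b(x|_Z,y|_Z)=b_I(x,y)$.

Let $N_\pm \subseteq H^j(Z;\mcE)$ be the kernel of $\delta_\pm$.
Then $N_-$ consists of the classes that extend with compact support over $h^{-1}(r',c]$,
and $N_+$ of those that extend with compact support over $h^{-1}[c,t)$.
If $u \in N_\pm$ and $v$ extends over the same half with any support, then $\delta_\pm(uv)=0$ and so $b(u,v)=0$.
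Hence $b$ vanishes on $N_-$ and on $N_+$. Since $[c,t) \subseteq I$, the space $N_+$ is also orthogonal to every class restricted from $H(I)$.

Suppose that $x \in H(I)$ is orthogonal to the image of $H(J)$. By (D), $\delta(x|_Z)=0$.
By exactness, $(\delta_-(x|_Z),0)=(\delta_-u,\delta_+u)$ for some $u$.
Thus $x|_Z=n_-+n_+$, with $n_+=u \in N_+$ and $n_- \in N_-$.
If $x'$ is a second such class, with $x'|_Z=n'_-+n'_+$, then
\[
b_I(x,x')=b(x|_Z,n'_-)=b(n_+,n'_-)=b(n_+,x'|_Z)=0.
\]

Let $V$ be the quotient of $H(I)$ by its radical and let $S \subseteq V$ be the image of $H(J)$.
We have shown that the form vanishes on $S^\perp$, so $S^\perp \subseteq S$.
Hence $V$ is the orthogonal sum of $S/S^\perp$ and a hyperbolic space.
The signature of $S/S^\perp$ is that of $b_J$.
\end{proof}

\subsection{The index}

By Atiyah \cite{Atiyah} and Meyer \cite{Meyer}, there is a closed oriented surface $\Sigma$ and a local system $\mcE_1$ on $\Sigma$,
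with a non-degenerate skew form, such that $H^1(\Sigma;\mcE_1)$ has non-zero signature.
Following Gromov \cite{Gromov}, let $B=\Sigma^j$ and let $\mcE$ be the $j$th external tensor power of $\mcE_1$.
In the K\"unneth decomposition of $H^j(B;\mcE)$, the summands other than $H^1(\Sigma;\mcE_1)^{\otimes j}$ form hyperbolic pairs.
So $H^j(B;\mcE)$ has non-zero signature.

As $\Sigma \times \bR$ embeds as an open subset of $\bR^3$, induction on $j$ gives an open embedding of $T=B \times \bR$ in $\bR^d$.
Fix one with image in the open ball of radius $1/4$.
Write $\pr \co T \to \bR$ for the projection and regard $\mcE$ as a local system on $T$.
Let $s \neq 0$ be the signature of the Novikov form of $(T,\pr,\mcE)$, for the orientation of $\bR^d$.

\begin{definition}
Let $X$ be a duality space. A \emph{test map} is a based map $\varphi \co X^+ \to S^d=(\bR^d)^+$.
Its \emph{degree} is the real number $\deg\varphi=\int\varphi^*\iota$, where $\iota$ is the standard generator of $H^d(S^d;\bZ)$.
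Its \emph{signature} $\sigma(\varphi)$ is that of the Novikov form of
\[
U=\varphi^{-1}(T), \qquad h=\pr \circ\, \varphi, \qquad \varphi^*\mcE.
\]
\end{definition}

The map $h$ is proper because $B$ is compact and $T$ misses the base point.
For $W \subseteq X$ open, a based map $W^+ \to S^d$ gives a test map on $X$ by collapsing the complement of $W$.
We say that such a test map is \emph{supported} in $W$.

\begin{lemma}\label{lem:homotopy}
Based homotopic test maps have the same signature.
\end{lemma}
\begin{proof}
We show that $\sigma$ is locally constant for the uniform topology. Fix $\varphi$ and put $K=h^{-1}[-2,2]$.
Let $\varphi'$ be a second test map, with associated data $U'$ and $h'$. If $\varphi'$ is close enough to $\varphi$, then:
\begin{enumerate}
\item $K \subseteq U'$, the two maps $K \to T$ are homotopic, and $|h-h'|<1/4$ on $K$,
\item $(h')^{-1}(I) \subseteq K$, where $I=(-1/4,1/4)$.
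\end{enumerate}
Choose a continuous $\lambda \co \bR \to [0,1]$ that equals $1$ on $[-1,1]$ and has support in $(-2,2)$.
Define $h'' \co U \to \bR$ to be $h+\lambda(h)(h'-h)$ on $K$ and $h$ elsewhere.
As $|h-h''|<1/4$, the map $h''$ is properly homotopic to $h$. It therefore defines the same class $\theta$ and the same form $b_\bR$.

The sets $(h'')^{-1}(I)$ and $(h')^{-1}(I)$ both lie in $h^{-1}(-1/2,1/2)$, where $h''=h'$. Hence they are equal.
On this set the homotopy in (1) gives an isometry $\varphi^*\mcE \cong (\varphi')^*\mcE$.
Applying Lemma \ref{lem:novikov} to $h''$ and to $h'$ gives $\sigma(\varphi)=\sigma(\varphi')$.
\end{proof}

\begin{lemma}\label{lem:multiple}
If $\mu \co S^d \to S^d$ is a based map of degree $m>0$, then $\sigma(\mu\varphi)=m\,\sigma(\varphi)$.
\end{lemma}
\begin{proof}
Choose $m$ disjoint open balls in $\bR^d$.
Let $\mu_i$ map the $i$th ball onto $\bR^d$ by an orientation preserving homeomorphism and send its complement to infinity.
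Each $\mu_i$ is homotopic to the identity.
By Lemma \ref{lem:homotopy} we may assume that $\mu$ agrees with $\mu_i$ on the $i$th ball and is constant elsewhere.
The form of $\mu\varphi$ is then the orthogonal sum of the forms of the maps $\mu_i\varphi$.
\end{proof}

As $d$ is odd, $\pi_i(S^d)$ is finite for $i>d$, by Serre \cite{Serre}.
The telescope of self-maps of $S^d$ of degrees $2,3,4,\dots$ is therefore a $K(\bQ,d)$.
This space represents \v{C}ech cohomology on compact spaces, by Huber \cite{Huber}, and a compact subset of it lies in a finite stage.
So for any space $X$ we have the following.
\begin{enumerate}
\item[(S1)] Each class in $H^d_c(X;\bQ)$ has a positive multiple of the form $\varphi^*\iota$.
\item[(S2)] If $\varphi^*\iota=\psi^*\iota$ in $H^d_c(X;\bQ)$, then $\mu\varphi \simeq \mu\psi$ for some based $\mu$ of positive degree.
\end{enumerate}

\begin{proposition}\label{prop:index}
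Let $X$ be a connected duality space. Every non-empty open subset of $X$ supports a test map of positive degree. The \emph{index}
\[
\ind(X)=\frac{\sigma(\varphi)}{s \cdot \deg\varphi}
\]
is the same for all test maps $\varphi$ of positive degree. A connected oriented manifold has index one.
\end{proposition}
\begin{proof}
For any open set $W$ we have $H^d_c(W)=H^d_c(W;\bQ) \otimes \bR$. The first statement follows from (N) and (S1).

Let $\varphi$ and $\psi$ have positive degree.
As $H^d_c(X;\bQ)$ has dimension one, there are positive integers with $m\,\varphi^*\iota=m'\psi^*\iota$ in that group.
Compose $\varphi$ and $\psi$ with self-maps of $S^d$ of degrees $m$ and $m'$.
By (S2) and Lemmas \ref{lem:homotopy} and \ref{lem:multiple}, we get $m\,\sigma(\varphi)=m'\sigma(\psi)$.
Since also $m\deg\varphi=m'\deg\psi$, the two ratios agree.

For a manifold, the collapse onto an oriented chart has degree one and signature $s$.
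\end{proof}

\section{The index in a tower}\label{sec:towers}

We compute the index first from a test map with small support and then from a test map pulled back along a tower.
Comparing the answers gives Theorem \ref{thm:duality}.

\subsection{Counting sheets}

\begin{lemma}\label{lem:weight}
Let $q \co X \to Y$ be a weighted map of non-zero degree from a connected duality space.
If $w$ is a value of the weight of a sheet of $q$, then $\ind(Y)=w \cdot \ind(X)$.
\end{lemma}
\begin{proof}
Shrink the sheet $U$ so that its weight is constant with value $w$, and put $W=q(U)$.
For $z \in H^d_c(W)$, Lemmas \ref{lem:transfer} and \ref{lem:image} give
\[
\int_X (q|_U)^*z=\int_X 1_U \cup q^*z=\int_Y \tau(1_U) \cup z=w\int_Y z.
\]
So the homeomorphism $q|_U \co U \to W$ scales integrals by $w$.
Let $\varphi$ be a test map of positive degree supported in $W$ and let $\psi$ be the corresponding test map supported in $U$.
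Their Novikov forms differ by the positive factor $w$, so $\sigma(\psi)=\sigma(\varphi)$. On the other hand, $\deg\psi=w\deg\varphi$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $q \co X \to Y$ be a weighted map of non-zero degree with scattered fibres, where $X$ is a connected duality space of non-zero index.
Then $\ind(Y) \neq 0$ and each fibre of $q$ has at most $\ind(X)/\ind(Y)$ points.
In particular, if $\ind(Y)=\ind(X)$ then $q$ is a homeomorphism.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:weight}, every sheet has the constant weight $w=\ind(Y)/\ind(X)$.
Sheets exist by Lemma \ref{lem:sheets}, so $w>0$.

Take $m$ distinct points of one fibre. As $q$ is open, they have disjoint open neighbourhoods $U_1,\dots,U_m$ with a common image.
Replace $U_1$ by a sheet inside it and cut the other sets down to lie over its image. Repeat for $U_2,\dots,U_m$.
This gives $m$ disjoint sheets with a common image, so $mw \leqslant 1$.
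\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{prop:continuity}
Let $(Y_k)$ be a tower whose limit $X$ is a connected duality space.
For all large $k$, the map $\pi_k$ has non-zero degree and $\ind(Y_k)=\ind(X)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:limit}, there is an $m$ such that $\pi_k$ has non-zero degree for all $k \geqslant m$.
These $Y_k$ are connected duality spaces by Lemma \ref{lem:image}.
Choose a test map $\varphi$ of positive degree on $Y_m$.
Its composites $\varphi_k$ on $Y_k$ and $\varphi_\infty$ on $X$ have the same degree as $\varphi$,
so we must show that $\sigma(\varphi_k)=\sigma(\varphi_\infty)$ for large $k$.

Let $U_k$ and $U_\infty$ be the preimages of $T$, and write $\mcE$ for each of its pullbacks.
Let $V$ be the quotient of $H^j(U_\infty;\mcE)$ by the radical of its Novikov form. This space is finite dimensional.
Let $S_k \subseteq V$ be the image of $H^j(U_k;\mcE)$.
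Pullback preserves the forms, so $S_k$ has signature $\sigma(\varphi_k)$.
The spaces $S_k$ increase with $k$, and it suffices to prove that their union is $V$.

Suppose that $x \in H^j(U_\infty;\mcE)$ is orthogonal to every $S_k$.
The class $x \cup \theta$ has compact support, so by Lemma \ref{lem:limit} it is $\pi_k^*z$ for some $k$ and some $z \in H^{j+1}_c(U_k;\mcE)$.
For each $y \in H^j(U_k;\mcE)$,
\[
\int_{Y_k} yz=\int_X (\pi_k^*y)\,x \cup \theta=0.
\]
By (D) for $Y_k$ we have $z=0$, so $x$ is in the radical.
The union of the $S_k$ thus has zero orthogonal complement in $V$, as required.
\end{proof}

\begin{theorem}\label{thm:duality}
Let $(Y_k)$ be a tower of weighted maps with scattered fibres.
If its limit is a connected duality space of non-zero index, then $q_k$ is a homeomorphism for all large $k$.
\end{theorem}
\begin{proof}
If $\pi_k$ has non-zero degree, then so do $\pi_{k+1}$ and $q_k$, and the integrals satisfy $\int_{Y_k}=\int_{Y_{k+1}} q_k^*$.
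For large $k$ we have $\ind(Y_k)=\ind(Y_{k+1}) \neq 0$ by Proposition \ref{prop:continuity}. Now apply Proposition \ref{prop:count}.
\end{proof}

\section{Towers whose limit is a manifold}\label{sec:manifolds}

We now prove Theorems \ref{thm:A} and \ref{thm:B}.
In the first two subsections, $(Y_k)$ is a tower of weighted maps with scattered fibres,
and its limit $X$ contains a connected $n$-manifold $M$ as a dense open subset.
Fix $a \geqslant 0$, depending only on $n$, so that $d=n+a$ is odd and at least three.

\subsection{Localising the tower}

\begin{lemma}\label{lem:local}
Let $V \subseteq M$ be a connected open set that contains a whole fibre of $\pi_m$.
Suppose that $O=\pi_m^{-1}\pi_m(V)$ lies in a chart of $M$. Then the spaces
\[
Y'_k=\pi_k(O) \times \bR^a, \qquad k \geqslant m,
\]
form a tower of weighted maps with scattered fibres, whose limit $X'=O \times \bR^a$ is a connected open subset of $\bR^d$.
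\end{lemma}
\begin{proof}
This is the original tower restricted over the open set $\pi_m(V)$ and multiplied by $\bR^a$. Only connectedness needs proof.
Each component of $O$ is clopen in $O$, and the map $O \to \pi_m(V)$ is open and closed with connected target.
So each component meets every fibre of this map. One of those fibres lies in $V$, hence there is only one component.
\end{proof}

\begin{lemma}\label{lem:spread}
Suppose that every point of some non-empty open subset of $M$ is alone in its $\pi_m$-fibre. Then $\pi_m$ is a homeomorphism.
\end{lemma}
\begin{proof}
Let $F \subseteq X$ be the set of points that are alone in their $\pi_m$-fibre, which is closed by Lemma \ref{lem:open}.
Let $A$ be the interior of $F \cap M$. We show that $A$ is closed in $M$.
As $M$ is connected and dense, this gives $F=X$.

Let $x \in M$ lie in the closure of $A$. Then $x \in F$ and $\pi_m$ is proper,
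so Lemma \ref{lem:local} applies to a small connected open neighbourhood $V$ of $x$.
For each $k \geqslant m$, the set $(A \cap O) \times \bR^a$ is a sheet of $X' \to Y'_k$ and is the full preimage of its image.
It therefore has weight one, and every compactly supported class on it is pulled back from $Y'_k$.
So $X' \to Y'_k$ has non-zero degree, and Lemma \ref{lem:weight} gives $\ind(Y'_k)=\ind(X')=1$.

By Proposition \ref{prop:count}, each map $Y'_{k+1} \to Y'_k$ is a homeomorphism. Hence $O \subseteq F$ and $x \in A$.
\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{thm:main}
Let $(Y_k)$ be a tower of weighted maps with scattered fibres, for instance a tower of ramified coverings.
If its limit contains a connected manifold as a dense open subset, then all but finitely many maps of the tower are homeomorphisms.
\end{theorem}
\begin{proof}
Let $V$ be an open ball with centre $x$ in a chart $\bR^n \subseteq M$.
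For any compact set $K$, the compact sets $\pi_k^{-1}\pi_k(K)$ decrease with intersection $K$.
Taking $K=\{x\}$ and $K=\overline{V}$ shows that the hypotheses of Lemma \ref{lem:local} hold at a large enough stage.

The limit $X'$ has index one, so by Theorem \ref{thm:duality} the tower $(Y'_k)$ is constant from some stage $m$ onwards.
Every point of $O$ is then alone in its $\pi_m$-fibre.
By Lemma \ref{lem:spread}, $\pi_m$ is a homeomorphism, and hence so is $q_k$ for all $k \geqslant m$.
\end{proof}

When the fibres are small, we can compute the index without passing to a later stage.

\begin{theorem}\label{thm:newman}
For each $n$ there is an $\varepsilon>0$ with the following property.
Take a tower as in Theorem \ref{thm:main} and a chart $\bR^n \subseteq M$.
If every fibre of $\pi_0$ that meets the open unit ball lies in the chart and has diameter less than $\varepsilon$, then $\pi_0$ is a homeomorphism.
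\end{theorem}
\begin{proof}
Take $\varepsilon<1/2$. Lemma \ref{lem:local} applies with $m=0$ and $V$ the open unit ball.
As $\pi_0$ is proper, $\pi_0(O)$ is covered by open sets whose preimages have diameter less than $\varepsilon$.
Choose a point in each preimage and average these points using a partition of unity.
After multiplying by the identity of $\bR^a$ we obtain a map $g \co Y'_0 \to \bR^d$,
whose composite $f \co X' \to \bR^d$ satisfies $|f(x)-x|<\varepsilon$.

Let $c \co \bR^d \to S^d$ be the identity on the ball of radius $1/4$,
map the open ball of radius $1/2$ homeomorphically onto $\bR^d$, and send all other points to infinity.
The map $cg$ is constant outside the image of the closed ball of radius $1/2+\varepsilon$, which is a compact subset of $X'$.
So $cg$ defines a test map $\varphi$ on $Y'_0$, with composites $\varphi_k$ on $Y'_k$.
The straight line homotopy from $f$ to the inclusion shows that $cf$ has degree one.
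Hence each $X' \to Y'_k$ has non-zero degree and $\deg\varphi_k=1$.

Put $U=f^{-1}(T)$ and $h=\pr \circ f$, and let $T_1=B \times (-1,1)$ and $K=B \times [-1/2,1/2]$.
For $\varepsilon$ small, depending only on the embedding of $T$, the following hold.
\begin{enumerate}
\item $T_1 \subseteq U$, and $f|_{T_1}$ is homotopic in $T$ to the inclusion.
\item The zeros of $h$ lie in $K$, and $h$ has the same sign as $\pr$ on $T_1 \setminus K$.
\end{enumerate}
Up to a fixed sign, $\theta \in H^1_c(U)$ is the image of the class in $H^1(U,U \setminus K)$ given by the coboundary of the indicator function of $\{h>0\}$.
By (2) and excision, $\theta$ is the extension by zero of the standard class on $T_1$.
Identify $f^*\mcE$ with $\mcE$ on $T_1$ using (1). For $U_k=\varphi_k^{-1}(T)$, the composite
\[
H^j(U_k;\varphi_k^*\mcE) \longrightarrow H^j(U;f^*\mcE) \longrightarrow H^j(T_1;\mcE)
\]
then preserves the Novikov forms. By (1) it is surjective already on the classes pulled back from $T$.
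Thus $\sigma(\varphi_k)=s$ and $\ind(Y'_k)=1$ for every $k \geqslant 0$.

By Proposition \ref{prop:count} the tower $(Y'_k)$ is constant. Lemma \ref{lem:spread} completes the proof.
\end{proof}

\subsection{Applications}

The first application involves no group.
It covers, for example, spaces obtained by adjoining an infinite sequence of nested radicals.

\begin{corollary}
Let $Y_0$ be a space. For $k \geqslant 1$, let $P_k$ be a monic polynomial of positive degree whose coefficients are continuous functions on $Y_{k-1}$,
and let $Y_k \subseteq Y_{k-1} \times \bC$ be its zero set.
Suppose that the subspace of $Y_0 \times \bC^{\bN}$ defined by $P_1=P_2=\cdots=0$ is a connected manifold.
Then for all large $k$, the polynomial $P_k$ has just one distinct root at each point of $Y_{k-1}$.
\end{corollary}
\begin{proof}
Combine Example \ref{ex:ramified} and Theorem \ref{thm:main}.
\end{proof}

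Towers of orbit spaces give a new proof of the main theorem of \cite{OAI}.

\begin{corollary}
A second countable locally compact group that acts continuously and effectively on a connected manifold $M$ is a Lie group.
\end{corollary}
\begin{proof}
By the classical reduction recalled in \cite[Introduction]{Pardon},
such a group is a Lie group provided that no group $\bZ_p$ of $p$-adic integers acts effectively on $M$.
Given an action of $\bZ_p$, the spaces $Y_k=M/p^k\bZ_p$ form a tower of orbit maps of groups of order $p$.
The map $M \to \lim_k Y_k$ is a proper continuous bijection, hence a homeomorphism.
By Theorem \ref{thm:main}, some $p^k\bZ_p$ acts trivially.
\end{proof}

Theorem \ref{thm:duality} also applies to spaces that have no manifold points.

\begin{corollary}
Let $M$ be a connected oriented manifold and let $f \co M \to X$ be a proper surjection whose fibres have the real cohomology of a point.
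Then every tower of weighted maps with scattered fibres and limit $X$ is eventually constant.
\end{corollary}
\begin{proof}
After multiplying everything by $\bR^a$, we may assume that $M$ has odd dimension at least three.
By proper base change, $f^*$ is an isomorphism over every open subset of $X$, for every local system, with or without compact supports.
So $X$ is a duality space with $\int_X=\int_M f^*$, and composing with $f$ preserves the degree and signature of a test map.
Hence $\ind(X)=1$.
\end{proof}

\begin{example}\label{ex:sharp}
Theorem \ref{thm:main} needs both the transfers and a hypothesis on the limit.

Let $Y_k$ be obtained from $[0,1]$ by identifying $2^{-i}$ with $3 \cdot 2^{-i-2}$ for each $i \geqslant k$.
Each map $Y_{k+1} \to Y_k$ identifies exactly one pair of points, and the limit is $[0,1]$.
These maps are not open, so they are not weighted.

Now let each $Y_k$ be a countable product of circles, and let $q_k$ square the $k$th coordinate.
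This is a tower of double coverings. Its limit is again a countable product of circles, which is compact, connected and locally connected.
\end{example}

\end{document}
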